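\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{feq}{FE}

\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CS}{\mathcal S}
\newcommand{\bL}{\overline{\mathcal L}}
\newcommand{\tB}{\widetilde{\mathcal B}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\La}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\CoLie}{CoLie}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Li}{Li}
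\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\spe}{sp}

\title[The Grassmannian complex in arbitrary weight]{The Grassmannian complex and polylogarithmic complexes in arbitrary weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goncharov predicted that the complex of configurations of vectors in $F^n$ maps to his polylogarithmic complex of weight $n$, and that the latter is quasi-isomorphic to a thickened complex built from all multiple polylogarithms. This is known for $n\le 4$.

We prove both statements in every weight, with one modification: the $m$-th polylogarithm group is replaced by the space of multiple polylogarithms of weight $m$ whose truncated cobracket vanishes. Conjecturally these two spaces coincide. The result holds for every infinite field of positive characteristic, and in characteristic zero it requires only square roots. The main step shows that, over these fields, the Lie coalgebra of multiple polylogarithms is cofree modulo weight one.
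\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an infinite field and $n\ge2$. Configurations of $N$ vectors in general position in $F^n$ span a space $C_N(n)$, and omitting vectors makes these spaces into the Grassmannian complex. Goncharov's approach to Zagier's conjecture \cite{Go95,Go94} asks for a morphism from this complex to his polylogarithmic complex
\[
\Gamma_F(n):\quad \CB_n\to\CB_{n-1}\otimes F^\times\to\dots\to\CB_2\otimes\La^{n-2}F^\times\to\La^nF^\times ,
\]
where $\CB_m$ is spanned by classical $m$-logarithms. The map on the right is an elementary expression in determinants. The problem is to find the other $n-1$.

Goncharov solved it for $n\le3$. From weight $4$ on, configurations lead more naturally to a thickened complex, the weight $n$ part of $\La^\bullet\CL(F)$, where $\CL(F)$ is the Lie coalgebra of multiple polylogarithms. It contains \emph{mixed components} such as $\La^2\CB_2$, with several factors of weight greater than one. Gangl \cite{Ga18} gave three of the four maps to the thickened complex in weight $4$, together with an integrability condition for the fourth. Goncharov and Rudenko \cite{GR} settled weight $4$, including the passage from the thickened complex to $\Gamma_F(4)$. Charlton, Gangl and Radchenko \cite{CGR} then found an explicit quadruple ratio. They also modified the Grassmannian $5$-logarithm to a function which conjecturally reduces to $\Li_5$. In arbitrary weight, a left hand map with values in all multiple polylogarithms is provided by the Grassmannian polylogarithms; see \cite{Go13,CGR,MR} and the cocycle of Kupers, Rudenko and Sierra \cite[\S6]{KRS2}.

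We construct \emph{all $n$ maps, in every weight $n$, with no mixed components} (Theorem~\ref{main}). The target has the shape of $\Gamma_F(n)$, with $\CB_m$ replaced by
\[
\tB_m(F)=\{\xi\in\CL_m(F):\ \delta\xi\in\CL_{m-1}(F)\wedge F^\times\}\ \supseteq\ \CB_m(F).
\]
In positive characteristic there is no further hypothesis on $F$, and the arguments of the polylogarithms are rational functions of the configuration. In characteristic zero they are obtained from rational functions by repeatedly taking square roots.

To remove the mixed components we prove that $\CL(F)/\CL_1(F)$ is cofree (Theorem~\ref{free}). This is the freeness assertion in Goncharov's conjecture \cite[Conj.~1.20]{Go94}, for the Lie coalgebra $\CL(F)$. For quadratically closed $F$, Charlton, Gangl, Radchenko and Rudenko \cite{CGRR} deduced it from the unproved equalities $\tB_m=\CB_m$. Our proof is unconditional. It borrows their use of distribution relations to separate weights, and in characteristic $p$ the Frobenius takes the place of root extraction.

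We do not prove that $\tB_m=\CB_m$. This is the depth one case of Goncharov's depth conjecture. In characteristic zero it is known for $m\le4$, the case $m=4$ being due to Gangl \cite{Ga16} (see also \cite{GR} and \cite[\S1.4]{MR}). For $n\ge5$ our result therefore stops short of a formula in $\Li_n$ alone.

\section{A morphism of complexes}

\noindent{\bf Notation.}
All fields are infinite, and all groups occurring in complexes are tensored with $\Q$. Fix a prime $\ell$. We call $F$ \emph{admissible} if it has characteristic $\ell$, or if $T^\ell-a$ splits into linear factors over $F$ for every $a\in F$. For a suitable $\ell$ this covers every field of positive characteristic and every quadratically closed field.

A tuple of vectors in $F^n$ is in general position if every subtuple of at most $n$ vectors is linearly independent. The $GL_n(F)$-orbits of such $N$-tuples form a basis of $C_N(n)$, and
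\[
d(v_1,\dots,v_N)=\sum_i(-1)^{i-1}(v_1,\dots,\widehat{v_i},\dots,v_N).
\]

For a Lie coalgebra $\CM$ we write $H^j(\CM)$ for the cohomology of $(\La^\bullet\CM,\delta)$. The cofree Lie coalgebra $\CoLie(E)$ consists of words $[e_1|\dots|e_r]$ in $E$ modulo shuffle products, with
\[
\delta[e_1|\dots|e_r]=\sum_{i=1}^{r-1}[e_1|\dots|e_i]\wedge[e_{i+1}|\dots|e_r].
\]
It has $H^1=E$ and $H^j=0$ for $j\ge2$. If $\CM$ is positively graded, a linear map $\CM_1\to E$ extends uniquely to a graded morphism $\CM\to\CoLie(E)$, the associated \emph{symbol}.

We take $\CL(F)=\bigoplus_{n\ge1}\CL_n(F)$ to be the Lie coalgebra of formal multiple polylogarithms of Charlton, Matveiakin, Radchenko and Rudenko. It is functorial in $F$ and has the following properties \cite[\S2]{CMRR}.

\begin{enumerate}
\item[(L1)] $\CL_n(F)$ is spanned by correlators $\Cor(x_0,\dots,x_n)$ with $x_i\in F$. They are invariant under cyclic permutations and under translation of the entries. For $n\ge2$ they are invariant under scaling, and $\Cor(x,0,\dots,0)=0$. Moreover $\CL_1(F)=F^\times$, with $\Cor(x_0,x_1)=\log(x_1-x_0)$ and $\Cor(x,x)=0$.
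\item[(L2)] With indices modulo $n+1$,
\[
\delta\Cor(x_0,\dots,x_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}\Cor(x_j,\dots,x_{j+i})\wedge\Cor(x_j,x_{j+i+1},\dots,x_{j+n}).
\]
Each term cuts the cyclic word from a vertex $x_j$ to an edge $(x_{j+i},x_{j+i+1})$.
\item[(L3)] For each generator $\pi$ of $F(t)$ over $F$ there is a morphism of Lie coalgebras $\spe_\pi:\CL(F(t))\to\CL(F)$, the specialisation at $\pi=0$. It is left inverse to $\CL(F)\to\CL(F(t))$. If $x_i=b+\pi^sy_i$, where the $y_i$ are regular at $\pi=0$ with values $\bar y_i$ not all equal, then it sends $\Cor(x_0,\dots,x_n)$ to $\Cor(\bar y_0,\dots,\bar y_n)$. In particular $\spe_{c\pi}=\spe_\pi$ in weight $\ge2$ for $c\in F^\times$.
\item[(L4)] If $n\ge2$, $\xi\in\CL_n(F(t))$ and $\delta\xi=0$, then $\xi\in\CL_n(F)$.
\end{enumerate}
We write $0^m$ for a string of $m$ zeros. By $\CB_m(F)$ we mean the subspace of $\CL_m(F)$ spanned by the classical polylogarithms $\Cor(0^{m-1},1,x)$.

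\subsection{The target complex and the statement}
Put $\bL=\CL(F)/\CL_1(F)$. For $m\ge2$ the space $\tB_m$ is the kernel of the cobracket on $\bL_m$. Let $m\ge3$ and $\xi\in\tB_m$, and write $\delta\xi=\sum\xi_i\wedge y_i$ with linearly independent $y_i\in F^\times$. Then $\delta^2\xi=0$ forces $\xi_i\in\tB_{m-1}$. Hence the lower row of the following diagram is a subcomplex of $\La^\bullet\CL(F)$, in degrees $1,\dots,n$. We denote it by $\tG_F(n)$.
\begin{equation}\label{diagram}
\vcenter{\xymatrix@C=11pt{
C_{2n}(n)\ar[r]\ar[d]^{f_{2n}(n)}&C_{2n-1}(n)\ar[r]\ar[d]^{f_{2n-1}(n)}&\cdots\ar[r]&C_{n+2}(n)\ar[r]\ar[d]^{f_{n+2}(n)}&C_{n+1}(n)\ar[d]^{f_{n+1}(n)}\\
\tB_n\ar[r]&\tB_{n-1}\otimes F^\times\ar[r]&\cdots\ar[r]&\tB_2\otimes\La^{n-2}F^\times\ar[r]&\La^nF^\times}}
\end{equation}

\subsubsection{The map $f_{n+1}(n)$}
Let $\Delta_i$ be the determinant of $v_0,\dots,\widehat{v_i},\dots,v_n$, and write $v_0=\sum_{i\ge1} a_iv_i$, so that $a_i=\pm\Delta_i/\Delta_0$. Put
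\begin{equation}\label{right}
f_{n+1}(n)(v_0,\dots,v_n)=a_1\wedge\dots\wedge a_n=\frac1{n!}\Alt_{n+1}\big(\Delta_1\wedge\dots\wedge\Delta_n\big),
\end{equation}
where $\Alt_N$ is the signed sum over all permutations of $N$ vectors. For $n=4$ this is the map $f_5(4)$ of \cite{Ga18}, divided by $24$.

\subsubsection{The remaining maps}

\begin{thm}\label{main}
Let $F$ be admissible and $n\ge2$. There are alternating maps $f_N(n)$ as in \eqref{diagram}, with $f_{n+1}(n)$ given by \eqref{right}, such that
\[
\delta\circ f_N(n)=f_{N-1}(n)\circ d\quad(n+2\le N\le2n),\qquad f_{2n}(n)\circ d=0 .
\]
For any infinite ground field $k_0$, they can be chosen for all admissible extensions of $k_0$ at once, compatibly with all $k_0$-embeddings.
\end{thm}

The proof uses the following comparison with the thickened complex, which is proved in \S\ref{mixed}.

\begin{thm}\label{free}
Let $F$ be admissible. Then $H^j(\bL)=0$ for all $j\ge2$, that is, $\bL$ is cofree. For every $n\ge2$, the inclusion of $\tG_F(n)$ in the weight $n$ part of $\La^\bullet\CL(F)$ is a quasi-isomorphism.
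\end{thm}

We shall embed $\La^\bullet\CL(F)$ quasi-isomorphically in a complex in which the origin of $F^n$ is a cocycle of weight $n$ and degree $2n$. Resolving this cocycle by configurations will produce the maps.

\subsection{Correlators of linear forms}
Let $Z$ be a finite-dimensional $F$-vector space, with field of rational functions $F(Z)$. A \emph{linear correlator} is an element $\Cor(u_0,\dots,u_m)\in\CL_m(F(Z))$ with $m\ge1$ and $u_0,\dots,u_m\in Z^*$ affinely independent. Its \emph{span} is the $m$-dimensional space $B=\langle u_i-u_0\rangle$. By (L2), its cobracket is a sum of products of two linear correlators whose spans have direct sum $B$.

Thus $\CL(F)$ and the linear correlators span a Lie subcoalgebra. Let $\CS$ be its quotient by $\CL(F)$, and let $\CS(B)\subset\CS$ be spanned by the linear correlators with span $B$.

Given $0\ne h\in Z$, put $H=(Z/Fh)^*\subset Z^*$. Call a subspace of $Z^*$ \emph{horizontal} if it is not contained in $H$. The next lemma is a version of the description of polylogarithms by Steinberg modules in \cite{CRR,KRS1}.

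\begin{lem}\label{linear}
\begin{enumerate}
\item $\CS=\bigoplus_B\CS(B)$.
\item The quotient $\CF=\CS/\bigoplus_{B\subset H}\CS(B)$ embeds in the cofree Lie coalgebra on the set of horizontal lines. For horizontal $B$, the image of $\CS(B)$ is the span of the words $[L_1|\dots|L_m]$ with $L_1\oplus\dots\oplus L_m=B$.
\end{enumerate}
\end{lem}

\begin{proof}
Sending $\log u$ to the line $Fu$ defines a symbol $\sigma$ on $\CS$. It maps $\CS(B)$ to combinations of words whose lines have direct sum $B$.

Choose $t\in Z^*$ with $t(h)=1$ and put $k=F(Z/Fh)$. Then $F(Z)=k(t)$, and the horizontal lines are the $F(t-a)$ with $a\in H$. The symbol $\sigma_t$ of Lemma~\ref{fibre} in the appendix is obtained from $\sigma$ by discarding the words containing a line in $H$.

Let $\xi$ be a combination of linear correlators with horizontal spans, and suppose $\sigma_t\xi=0$. By Lemma~\ref{fibre}, $\xi\in\CL(k)$, so $\xi=\spe_{1/t}\xi$. For a linear correlator with horizontal span,
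\[
\spe_{1/t}\Cor(u_0,\dots,u_m)=\Cor(u_0(h),\dots,u_m(h))\in\CL(F).
\]
Hence $\xi=0$ in $\CS$.

Since $F$ is infinite, any finite set of spans is horizontal for some $h$. So $\sigma$ is injective, which gives (1). For a fixed $h$ the same argument gives the injectivity in (2). Finally, a word $[t-a_1|\dots|t-a_m]$ in independent horizontal lines is the image of the linear correlator $\Cor(t,a_1,\dots,a_m)$, again by Lemma~\ref{fibre}.
\end{proof}

\subsection{A Gersten complex}
Let $\CA(Z)\subset\La^\bullet\CL(F(Z))$ be spanned by the products $\alpha\wedge\xi_1\wedge\dots\wedge\xi_r$, $r\ge0$, where $\alpha\in\La^\bullet\CL(F)$ and the $\xi_i$ are linear correlators whose spans form a direct sum. This is a subcomplex.

Let $Z'=\ker u$ be a hyperplane. Write $\CL(F(Z))=\Q\log u\oplus\CL^0$, where $\CL^0$ consists of the units along $Z'$ in weight one and of everything in higher weight. Identify $F(Z)$ with $F(Z')(u)$ and put
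\[
\res_{Z'}(\alpha+\log u\wedge\beta)=\spe_u\beta\qquad(\alpha,\beta\in\La^\bullet\CL^0).
\]
Up to sign, a generator of $\CA(Z)$ has the form $\log u_1\wedge\dots\wedge\log u_q\wedge\beta$, where $\beta$ is a product of elements of $\CL(F)$ and of linear correlators of weight $\ge2$. On such a generator, $\res=\sum_{Z'}\res_{Z'}$ equals
\begin{equation}\label{res}
\sum_{i=1}^q(-1)^{i-1}\big(\log u_1\wedge\dots\wedge\widehat{\log u_i}\wedge\dots\wedge\log u_q\wedge\beta\big)\big|_{\ker u_i}.
\end{equation}
Because the spans are independent, the $i$-th term lies in $\CA(\ker u_i)$. The formula also shows that $\res\circ\res=0$.

Next, $\res_{Z'}\delta=-\delta\res_{Z'}$ on $\CA(Z)$. This is clear for a generator with a factor $\log(cu)$, $c\in F^\times$. For the other generators we need $\res_{Z'}\delta\xi=0$ for a linear correlator $\xi=\Cor(u_0,\dots,u_m)$. A factor $\log(cu)$ occurs in $\delta\xi$ only if $u_{i+1}-u_i=cu$ for some $i$ modulo $m+1$. It is then multiplied by
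\[
\pm\big(\Cor(\dots,\widehat{u_i},\dots)-\Cor(\dots,\widehat{u_{i+1}},\dots)\big),
\]
which restricts to zero on $Z'$.

For a finite-dimensional $F$-vector space $V$ we thus obtain a complex
\[
G(V)=\bigoplus_{Z\subset V}\CA(Z),\qquad D=\delta+\res,
\]
where $Z$ runs over the linear subspaces. If $Z$ has codimension $c$, an element of $\CA(Z)$ of degree $j$ and weight $w$ is given degree $j+2c$ and weight $w+c$. Then $D$ has degree one and preserves the weight. The construction is compatible with linear isomorphisms and with field extensions.

The following homotopy invariance is modelled on that of Gersten complexes in Milnor $K$-theory \cite{Rost}.

\begin{prop}\label{gersten}
The inclusion $\La^\bullet\CL(F)\subset\CA(V)\subset G(V)$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
We have $G(0)=\La^\bullet\CL(F)$. So it suffices to show that, for $0\ne h\in V$, the pull-back $G(V/Fh)\to G(V)$ is a quasi-isomorphism.

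\smallskip
1. \emph{A single subspace.} Let $Z\ni h$ and $\bar Z=Z/Fh$. We claim that the inclusion
\begin{equation}\label{small}
\CA'=\CA(\bar Z)\oplus\bigoplus_{u\in Z^*,\ u(h)=1}\log u\wedge\CA(\bar Z)\ \subset\ \CA(Z)
\end{equation}
is a quasi-isomorphism. Lift each $\CS(B)$ linearly to the space generated by the linear correlators with span $B$. Every such correlator is then a lift plus an element of $\CL(F)$. Lemma~\ref{linear}(1) gives
\[
\CA(Z)=\La^\bullet\CL(F)\otimes\bigoplus_{\{B_1,\dots,B_r\}}\CS(B_1)\wedge\dots\wedge\CS(B_r),
\]
summed over the sets of independent non-zero subspaces. Let $s$ be the sum of the dimensions of all the $B_i$, and let $a$ be the same sum over the horizontal ones. The differential increases neither number, and $\CA'$ is the part with $a\le1$.

Filter by $s+a$. The associated graded differential preserves the sum $B$ of the non-horizontal $B_i$ and the sum $A$ of the horizontal ones. The summand belonging to $(B,A)$ is a tensor product of three complexes, formed by the constant, the non-horizontal and the horizontal factors. The last of these carries the differential of $\CF$. By Lemma~\ref{linear}(2) it is a direct sum, over the decompositions $A=L_1\oplus\dots\oplus L_a$ into horizontal lines, of the multilinear parts of $\La^\bullet\CoLie(\Q L_1\oplus\dots\oplus\Q L_a)$. These are acyclic for $a\ge2$, and the claim follows.

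\smallskip
2. \emph{All subspaces.} Filter $G(V)$ and $G(V/Fh)$ by the dimension of the image of the subspace in $V/Fh$. The graded piece of $G(V)$ lying over $\bar Z$ is the total complex of
\[
\CA(Z)\xrightarrow{\ \res\ }\bigoplus_{u\in Z^*,\ u(h)=1}\CA(\ker u).
\]
By step 1 we may replace $\CA(Z)$ by $\CA'$. This map kills $\CA(\bar Z)$ and sends $\log u\wedge\CA(\bar Z)$ isomorphically onto $\CA(\ker u)$, since $\ker u\cong\bar Z$. So the inclusion of $\CA(\bar Z)$ in the graded piece is a quasi-isomorphism.
\end{proof}

\subsection{Defining and relating the maps $f_N(n)$}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $V=F^n$, let $G$ be the weight $n$ part of $G(V)$, and put $\tG=\tG_F(n)$. By Theorem~\ref{free} and Proposition~\ref{gersten}, the complex $G/\tG$ is acyclic.

To each tuple $v=(v_1,\dots,v_N)$ in general position, $0\le N\le2n+1$, we shall attach $\eta(v)\in G^{2n-N}$ and $f_N(v)\in\tG^{2n+1-N}$ such that
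\begin{equation}\label{eta}
\eta(dv)=D\eta(v)+(-1)^{N-n-1}f_N(v).
\end{equation}
We also require $\eta(gv)=g\,\eta(v)$ and $f_N(gv)=f_N(v)$ for $g\in GL(V)$.

\smallskip
1. \emph{At most $n$ vectors.} Let $u_1,\dots,u_N$ be the coordinates on $Z=\langle v_1,\dots,v_N\rangle$ dual to the $v_i$. Put
\[
\eta(v)=\log u_1\wedge\dots\wedge\log u_N\in\CA(Z),\qquad f_N(v)=0 .
\]
In particular $\eta(\emptyset)=1\in\CA(0)$. Equation \eqref{eta} follows from \eqref{res}.

\smallskip
2. \emph{More than $n$ vectors.} Suppose that everything is defined for fewer than $N$ vectors. Equation \eqref{eta} for $dv$ gives
\begin{equation}\label{cycle}
D\eta(dv)=(-1)^{N-n-1}f_{N-1}(dv)\in\tG .
\end{equation}
Thus $\eta(dv)$ is a cocycle in $G/\tG$, and \eqref{eta} has a solution $(\eta(v),f_N(v))$. Choose one whenever $v_1,\dots,v_n$ is the standard basis. As $GL(V)$ acts simply transitively on bases, this choice extends uniquely to an equivariant one.

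Applying $D$ to \eqref{eta} and comparing with \eqref{cycle}, we find $\delta f_N(v)=f_{N-1}(dv)$. Since $\tG^0=0$, we have $f_{2n+1}=0$ and therefore $f_{2n}\circ d=0$.

\smallskip
3. \emph{The right hand map.} At the stage $N=n+1$ we adjust the choice before going on. Write $v=(v_0,\dots,v_n)$ and let $\eta_V$ be the component of $\eta(v)$ in $\CA(V)$. Then \eqref{eta} gives $\eta(dv)=\delta\eta_V+f_{n+1}(v)$. Let $\spe:\CL(F(V))\to\CL(F)$ specialise the coordinates, one after the other, to those of the point $v_0$.

For $i\ge1$, the term $\eta(v_0,\dots,\widehat{v_i},\dots,v_n)$ has a factor $\log u$ with $u(v_0)=1$, so $\spe$ kills it. The term $\eta(v_1,\dots,v_n)$ specialises to $a_1\wedge\dots\wedge a_n$. Hence
\[
a_1\wedge\dots\wedge a_n=\delta\spe\eta_V+f_{n+1}(v).
\]
Replacing $\eta(v)$ by $\eta(v)-\spe\eta_V$ turns $f_{n+1}$ into \eqref{right}.

\smallskip
4. \emph{Compatibility with embeddings.} Every field $k$ has an admissible closure $k'$. It equals $k$ in characteristic $\ell$, and otherwise it is the Galois extension obtained by repeatedly adjoining all $\ell$-th roots. An embedding of $k$ in an admissible field extends to $k'$, uniquely up to $\mathrm{Gal}(k'/k)$.

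Suppose that $\eta$ and $f$ are compatible with $k_0$-embeddings for fewer than $N$ vectors. The tuples in general position which begin with the standard basis form a variety over $k_0$. For each scheme-theoretic point of it, with residue field $k$, solve \eqref{eta} for the tautological tuple over $k'$. The left hand side is Galois invariant. The solution involves only finitely many elements of $k'$, so its Galois orbit is finite, and we replace it by the average over this orbit. This preserves \eqref{right}.

Any such tuple over an admissible extension $F$ of $k_0$ is the image of exactly one tautological tuple, under an embedding $k'\to F$ which is unique up to the Galois group. Transporting the invariant solution gives a well-defined and compatible choice.

\smallskip
Finally, the operators $\frac1{N!}\Alt_N$ commute with $d$, and \eqref{right} is alternating. So the maps $f_N(n)=f_N\circ\frac1{N!}\Alt_N$ have all the required properties.
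\end{proof}

Admissibility was used only through Theorem~\ref{free}. For an arbitrary infinite field the same argument gives a morphism to the thickened complex.

\section{Removing the mixed components}\label{mixed}

We now prove Theorem~\ref{free}. We filter $\bL$ so that the cobracket becomes a deconcatenation. In each bounded range of weights, the associated graded will then agree with a quotient of a cofree Lie coalgebra. This is enough, by the following lemma.

\begin{lem}\label{quotient}
Let $Y$ be a positively graded vector space and $\CM$ a graded quotient Lie coalgebra of $\CoLie(Y)$. Then $H^j(\CM)=0$ for $j\ge2$.
\end{lem}

\begin{proof}
Cohomology commutes with directed unions, so we may assume that $Y$ is finite-dimensional. The graded dual of $\CM$ is then a Lie subalgebra of a free Lie algebra. It is free by the Shirshov--Witt theorem \cite[Ch.~2]{Reu}, so its homology vanishes in degrees $\ge2$. This homology is the graded dual of $H^\bullet(\CM)$.
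\end{proof}

\subsection{A filtration by strings of zeros}
For $n\ge2$ and $0\le e\le n$, let $P_e\CL_n$ be spanned by the correlators
\begin{equation}\label{block}
\Cor(0^m,z_0,\dots,z_e),\qquad m=n-e,\quad z_i\in F .
\end{equation}
This is an increasing filtration, and we put $P_e\CL_n=\CL_n$ for $e>n$. It is not defined in the same way as the depth filtration, since zeros among the $z_i$ are counted. From (L1) we get:
\begin{enumerate}
\item[(i)] $P_0=0$;
\item[(ii)] if $z_0=0$ or $z_e=0$, then \eqref{block} lies in $P_{e-1}$;
\item[(iii)] if $m=0$, then \eqref{block} lies in $P_{e-1}$, as one sees on translating by $-z_0$.
\end{enumerate}
Accordingly the associated graded of $\bL$ is
\[
\CG=\bigoplus_{e,m\ge1}\CG_{e,m},\qquad\CG_{e,m}=P_e\CL_{e+m}/P_{e-1}\CL_{e+m}.
\]

Consider non-empty words $w=(x_1,k_1)\cdots(x_r,k_r)$ with non-zero $x_i\in F$ and integers $k_i\ge1$. The \emph{size} of $w$ is $e=k_1+\dots+k_r$. Attach to $w$ the sequence
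\begin{equation}\label{zw}
(z_0,\dots,z_e)=(1,\ 0^{k_1-1},x_1,\ 0^{k_2-1},x_1x_2,\ \dots,\ 0^{k_r-1},x_1\cdots x_r),
\end{equation}
and put
\[
\lambda_m(w)=(-1)^{r+1}\Cor(0^m,z_0,\dots,z_e)\in\CG_{e,m}\qquad(m\ge1).
\]
By (ii) and invariance under scaling, these elements span $\CG_{e,m}$.

\begin{lem}\label{deconcat}
The filtration is compatible with the cobracket of $\bL$, and in $\CG$ we have
\[
\delta\lambda_m(w)=\sum_{w=w'w''}\ \sum_{m'+m''=m}\lambda_{m'}(w')\wedge\lambda_{m''}(w''),
\]
where $w',w''$ are non-empty and $m',m''\ge1$.
\end{lem}

\begin{proof}
Apply (L2) to \eqref{block} with $m\ge1$ and $z_0z_e\ne0$. Factors of weight one vanish in $\bL$. There are three types of cuts.

\emph{Type 1: the vertex is one of the $m$ leading zeros.} The $e+1$ entries $z_i$ are distributed over the two factors. A factor which receives none of them vanishes. Otherwise they receive $q$ and $e+1-q$ consecutive ones, and the term lies in $P_{q-1}\wedge P_{e-q}$.

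\emph{Type 2: the vertex is some $z_j$, and the edge joins two of the $z_i$.} One factor contains none of the leading zeros. If its weight is $q$, then it lies in $P_{q-1}$ by (iii). The other factor lies in $P_{e-q}$.

\emph{Type 3: the vertex is some $z_j$, and the edge is adjacent to a leading zero.} These terms are
\[
-\Cor(0^{m'},z_0,\dots,z_j)\wedge\Cor(0^{m''},z_j,\dots,z_e)\in P_j\wedge P_{e-j},\qquad m'+m''=m .
\]

The first two types have total filtration at most $e-1$. By (i)--(iii), a term of the third type can survive in $\CG$ only if $0<j<e$, $z_j\ne0$ and $m',m''\ge1$. For the sequence \eqref{zw} such $j$ correspond to the factorisations $w=w'w''$. Scaling the second factor by $z_j^{-1}$ and inserting the signs gives the formula.
\end{proof}

The quasi-shuffle product of words is defined by
\[
aw*bw'=a(w*bw')+b(aw*w')+(a\cdot b)(w*w'),
\]
where $a,b$ are letters, $(x,k)\cdot(x',k')=(xx',k+k')$, and the empty word is the unit. With deconcatenation as coproduct this gives a Hopf algebra, graded by size. By Hoffman's theorem \cite{Hof} it is isomorphic, as a graded Hopf algebra, to the shuffle algebra on the same letters.

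Let $\CC=\bigoplus_{e\ge1}\CC_e$ be its Lie coalgebra of indecomposables. It is therefore \emph{cofree}. By FE~\ref{stuffle} in the appendix, $\lambda_m$ kills the products of non-empty words. So it induces surjections $\lambda_m:\CC_e\to\CG_{e,m}$.

\subsection{Separating the weights}
The hypothesis on $F$ enters only in the next lemma. The interpolation argument is the one used in \cite{CGRR}; here it is applied to whole words.

\begin{lem}\label{separate}
If $F$ is admissible, then for all $e,R\ge1$ the map
\[
(\lambda_1,\dots,\lambda_R):\ \CC_e\longrightarrow\CG_{e,1}\oplus\dots\oplus\CG_{e,R}
\]
is surjective.
\end{lem}

\begin{proof}
We first find a linear operator $\Psi$ on the span of the words of size $e$ such that
\[
\lambda_m\circ\Psi=\theta^m\lambda_m\quad\text{for all }m\ge1,
\]
where $\theta$ is $\ell$ or $\ell^{-1}$.

In characteristic $\ell$, let $\Psi w$ be $\ell^{-e}$ times the word obtained by raising every $x_i$ to the $\ell$-th power. FE~\ref{dist} gives the relation with $\theta=\ell$.

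Otherwise all the polynomials $T^\ell-z_i$ split, and we apply FE~\ref{dist} to the sequence \eqref{zw}. Each sequence $(y_0,\dots,y_e)$ on its right hand side has zeros in the same places as \eqref{zw}. After scaling, it is the sequence of a word of the same size and length as $w$. Let $\Psi w$ be the sum of these words, which does not depend on $m$. The relation holds with $\theta=\ell^{-1}$.

For $1\le i\le R$, choose $Q\in\Q[T]$ with $Q(\theta^i)=1$ and $Q(\theta^m)=0$ for the other $m\le R$. The image of $Q(\Psi)w$ has $i$-th component $\lambda_i(w)$, and its other components vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{free}]
Fix $M\ge1$ and put $\CI=\bigoplus_{m>Me}\CG_{e,m}$. If $m'+m''>M(e'+e'')$, then $m'>Me'$ or $m''>Me''$. Hence $\delta\CI\subset\CI\wedge\CG$, and $\CG/\CI$ is a Lie coalgebra. Define
\[
\lambda:\CC\to\CG/\CI,\qquad\lambda|_{\CC_e}=\sum_{m=1}^{Me}\lambda_m .
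\]
This map respects the grading by $e$. It is a morphism of Lie coalgebras by Lemma~\ref{deconcat}, and it is surjective by Lemma~\ref{separate}. Lemma~\ref{quotient} now gives $H^j(\CG/\CI)=0$ for $j\ge2$.

The coideal $\CI$ vanishes in weights $e+m\le M$, and $M$ was arbitrary. So $H^j(\CG)=0$ for $j\ge2$. The filtration $P$ is finite in each weight, and therefore $H^j(\bL)=0$ for $j\ge2$.

For the last assertion, filter $\La^\bullet\CL(F)$ by the number $q$ of factors of weight one. The graded pieces are the complexes $\La^\bullet\bL\otimes\La^qF^\times$. We have just shown that their cohomology is $\big(\Q\oplus\bigoplus_{m\ge2}\tB_m\big)\otimes\La^qF^\times$. In weight $n$ these are exactly the terms of $\tG_F(n)$. So the inclusion is a quasi-isomorphism on graded pieces, and hence a quasi-isomorphism.
\end{proof}

The known cases of $\tB_m=\CB_m$ recalled in the introduction give the following consequence of Theorem~\ref{main}.

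\begin{cor}
Let $F$ be quadratically closed of characteristic zero. In every weight $n$, the maps $f_N(n)$ with $N\le n+4$ take values in the terms of $\Gamma_F(n)$. If $\tB_m(F)=\CB_m(F)$ for $5\le m\le n$, then \eqref{diagram} is a morphism to $\Gamma_F(n)$.
\end{cor}

\begin{rem}
Besides the equality $\tB_m=\CB_m$, two points are left open. Our maps are defined recursively, and we have no closed formula for them. Also, for a general field $F$ of characteristic zero, Theorem~\ref{main} gives only a morphism to the Galois invariants of $\tG_{F'}(n)$, where $F'$ is the quadratic closure of $F$. We do not know whether the square roots can be avoided.
\end{rem}

\section{Appendix: Functional equations}

We first prove the criterion by which identities in $\CL$ are checked, and then the two families of equations used in \S\ref{mixed}. For the analytic functions these facts are classical (see \cite{Go01}). We need them in $\CL(F)$ and in every characteristic.

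Let $k$ be an infinite field. Let $\CM\subset\CL(k(t))$ be spanned by the correlators in which every non-zero difference of two entries has all its zeros and poles in $k\cup\{\infty\}$. It is a Lie subcoalgebra containing $\CL(k)$. Let $\sigma_t$ be the symbol attached to the projection
\[
\CM_1\to\CM_1/k^\times=\bigoplus_{a\in k}\Q\log(t-a).
\]

\begin{lem}\label{fibre}
The kernel of $\sigma_t$ is $\CL(k)$. If $\varphi\in k[t]$ is non-constant, $a_i\in k$, and all $\varphi-a_i$ split over $k$, then
\[
\sigma_t\Cor(\varphi,a_1,\dots,a_n)=[\varphi-a_1|\dots|\varphi-a_n].
\]
\end{lem}

\begin{proof}
Clearly $\sigma_t$ kills $\CL(k)$. In the cobracket of $\Cor(\varphi,a_1,\dots,a_n)$, the cuts at the vertex $\varphi$ give the deconcatenation, and every other cut has a factor in $\CL(k)$. The formula follows by induction on $n$.

Write $\CM=\CL(k)\oplus\CN$, where $\CN$ is the kernel of $\spe_{1/t}$. We show by induction on the weight $n$ that $\sigma_t$ is injective on $\CN$. This is clear for $n=1$.

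Let $n\ge2$, $\xi\in\CN_n$ and $\sigma_t\xi=0$. The component of $\delta\xi$ in $\La^2\CL(k)$ vanishes because $\spe_{1/t}\xi=0$. Its component in $\La^2\CN$ vanishes by induction. Hence $\delta\xi=\sum\alpha_i\wedge\nu_i$, with linearly independent homogeneous $\alpha_i\in\CL(k)$ and homogeneous $\nu_i\in\CN$.

The component of $\delta^2\xi=0$ in $\CL(k)\otimes\La^2\CN$ shows that $\delta\sigma_t\nu_i=0$. If $\nu_i$ has weight $\ge2$, it follows that $\sigma_t\nu_i=0$, and so $\nu_i=0$ by induction. Therefore
\[
\delta\xi=\sum_{a\in k}\alpha_a\wedge\log(t-a),\qquad\alpha_a\in\CL_{n-1}(k).
\]
Extend scalars to $k(c)$, with $c$ transcendental. The morphisms $\spe_{t-a}$ and $\spe_{c(t-a)}$ agree on $\xi$, hence on $\delta\xi$. Their difference on $\delta\xi$ is $\alpha_a\wedge\log c$. Since $\CL(k)$ embeds in $\CL(k(c))$ and does not contain $\log c$, we get $\alpha_a=0$. So $\delta\xi=0$, and (L4) gives $\xi\in\CL(k)\cap\CN=0$.
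\end{proof}

\begin{feq}[Distribution and Frobenius]\label{dist}
Let $m,e\ge1$ and $z_0,\dots,z_e\in F$ with $z_e\ne0$. Suppose that all $T^\ell-z_i$ split over $F$, and fix $y_e$ with $y_e^\ell=z_e$. Then
\[
\Cor(0^m,z_0,\dots,z_e)=\ell^m\sum_{y_0,\dots,y_{e-1}}\Cor(0^m,y_0,\dots,y_e),
\]
where $y_i$ runs over the $\ell$ roots of $T^\ell-z_i$, counted with multiplicity. In characteristic $\ell$ this reads
\[
\Cor(0^m,y_0^\ell,\dots,y_e^\ell)=\ell^{m+e}\Cor(0^m,y_0,\dots,y_e).
\]
\end{feq}

\begin{proof}
Replace $y_e$ by a variable $t$ and $z_e$ by $t^\ell$. By Lemma~\ref{fibre} the two sides have the same symbol $\sigma_t$, so their difference lies in $\CL(F)$. Under $\spe_{1/t}$ every term becomes $\Cor(0,\dots,0,1)=0$, so the difference is zero. Now specialise $t$ to $y_e$. This is plain substitution, since each correlator retains the distinct entries $0$ and $y_e$, or $0$ and $z_e$.
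\end{proof}

For a word $w=(x_1,k_1)\cdots(x_r,k_r)$ with sequence \eqref{zw}, and for $m\ge1$, put
\[
\Li_{m;w}=(-1)^r\big(\Cor(0^m,z_0,\dots,z_e)-\Cor(0^{m+1},z_0,\dots,z_{e-1})\big),
\]
and extend linearly in $w$. This is the multiple polylogarithm $\Li_{m;k_1,\dots,k_r}(x_1,\dots,x_r)$ of \cite{Ru} and \cite[\S2.2]{MR}. The second correlator lies in $P_{e-1}$, so the class of $\Li_{m;w}$ in $\CG_{e,m}$ is $-\lambda_m(w)$.

\begin{feq}[Quasi-shuffle]\label{stuffle}
For non-empty words $w,w'$ and $m\ge1$ we have $\Li_{m;w*w'}=0$ in $\CL(F)$.
\end{feq}

\begin{proof}
First let the $x_i$ occurring in $w$ and $w'$ be independent variables over $F$, and put $\xi=\Li_{m;w*w'}$. In each correlator of $\xi$, every non-zero difference of entries is, up to sign, a monomial or a monomial times $1-x_I$, where $x_I$ is a product of distinct variables. The $x_i$ and the $1-x_I$ are multiplicatively independent. The symbol of $\xi$ in these letters is computed from (L2) alone, so it is the same for all $F$.

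We evaluate it over $\C$. The symbol of $\Cor(a_1,\dots,a_{n+1})-\Cor(a_0,\dots,a_n)$ is the usual symbol of the iterated integral $I(a_0;a_1,\dots,a_n;a_{n+1})$, taken modulo shuffles. The usual symbol respects linear relations between the functions and takes products to shuffle products (see \cite[\S4.4]{Go05} and \cite[\S3]{CMRR}).

Scale the sequence \eqref{zw} so that $z_e=1$. The $m$ leading zeros contribute the factor $(\log s)^m/m!$ to the innermost integrand, and the generating series of these factors is $s^\epsilon$. Termwise integration gives, for $|x_i|<1$ and $|\epsilon|<1$,
\[
(-1)^r\sum_{m\ge0}\epsilon^m\,I(0;0^m,z_0,\dots,z_{e-1};1)=\sum_{0<n_1<\dots<n_r}\ \prod_{i=1}^r\frac{x_i^{n_i}}{(n_i+\epsilon)^{k_i}} .
\]
The series on the right multiply according to $*$. Comparing coefficients of $\epsilon^m$ shows that the function corresponding to $\xi$ is a sum of products. So the symbol of $\xi$ vanishes.

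All differences of entries have degree at most one in $t=x_1$. Lemma~\ref{fibre} therefore applies and gives $\xi=\spe_t\xi$. In the normalisation \eqref{zw}, every correlator has polynomial entries, among them $0$ and $1$, so specialisation is plain substitution. For each word in $w*w'$, setting $t=0$ makes $z_e$ vanish, and its two correlators then cancel by cyclic symmetry. Thus $\xi=0$. Specialising the variables one at a time to the given elements of $F$ completes the proof.
\end{proof}

\end{document}
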